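\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Isom}{Isom}

\title[Positive scalar curvature]{Positive scalar curvature on\\collapsing manifolds}
\author{Claude}
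\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed manifold with a lower sectional curvature bound admits a metric of positive scalar curvature unless it contains a ball of definite radius whose universal cover is almost Euclidean.
In particular, an almost nonnegatively curved manifold either admits positive scalar curvature or is diffeomorphic to an infranilmanifold.
Likewise, a collapsing manifold admits positive scalar curvature unless its fiber over the top stratum of the limit space has the homotopy type of an infranilmanifold.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We are concerned with the following problem.
All Riemannian manifolds are connected and of dimension $n\ge2$.

\begin{prob}\label{prob:main}
Let $M$ be a closed Riemannian $n$-manifold with $\sec\ge-1$ that is Gromov-Hausdorff close to a compact Alexandrov space $X$ of dimension $k<n$.
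What does the collapse imply about the smooth manifold $M$, and how does the answer depend on the fibers?
\end{prob}

If the curvature is also bounded above, then the fibers are infranilmanifolds \cite{CFG}.
A lower bound alone allows many others.
For instance, any action of a compact connected Lie group gives rise to a collapse to the orbit space with curvature bounded below \cite{Y}.
In general, $X$ is stratified by the main parts $\mathring E$ of its primitive extremal subsets \cite{PP}, and each stratum carries a \textit{regular fiber} $F_E\subset M$, well defined up to homotopy equivalence \cite{F:good}.
Fujioka \cite{F:euler} proved that
\begin{equation}\label{eq:euler}
\chi(M)=\sum_E\chi_c(\mathring E)\cdot\chi(F_E),
\end{equation}
which is the case $V_0$ of Alesker's conjecture \cite{A} on the intrinsic volumes $V_i$ of collapsing manifolds.
Here we study the fibers by means of another intrinsic volume, the total scalar curvature $V_{n-2}$.
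It turns out that any generic fiber whose homotopy type does not already occur under two-sided bounds forces $M$ to admit positive scalar curvature.

The basic case is the one where $X$ is a point.
A closed manifold is \textit{almost nonnegatively curved} if it has metrics with $\sec\cdot\diam^2\ge-\varepsilon$ for every $\varepsilon>0$.
The following was proposed in lectures on joint work of Cabezas-Rivas and Wilking.

\begin{conj}[Cabezas-Rivas and Wilking \cite{CW}]\label{conj:CW}
An almost nonnegatively curved manifold is either conformally equivalent to a manifold of positive scalar curvature or finitely covered by a nilmanifold.
\end{conj}

The closest earlier results of which we are aware are the following.
\begin{itemize}
\item If $\sec\ge0$, then either the metric is flat or a conformal change makes its scalar curvature positive. This is classical.
\item Lawson and Yau \cite{LY} proved that an effective action of a nonabelian compact connected Lie group yields positive scalar curvature.
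\item Lott \cite{L} asked whether the $\hat A$-genus of an almost nonnegatively curved spin manifold vanishes. Chen, Ge, and Han \cite{CGH} proved this when the fundamental group is infinite.
\item Cabezas-Rivas and Wilking \cite{CW} announced a positive answer to Lott's question, based on an extension of Gromov's almost flat manifold theorem \cite{G} to mixed curvature bounds.
\end{itemize}

Our main theorem requires neither a spin structure, nor symmetry, nor a diameter bound.
For $x\in M$, let $\tilde V(x,r)$ be the volume of the $r$-ball around a lift of $x$ in the universal cover of $B(x,r)$.
Let $\omega_n$ be the volume of the Euclidean unit ball, and put
\[M_{\eta,r}=\{x\in M\mid\tilde V(x,r)\ge(1-\eta)\omega_nr^n\}.\]
These are the points near which the collapse, if there is any, can be unwound.

\begin{thm}\label{thm:main}
For any $n$ and $\eta>0$ there exists $r=r(n,\eta)>0$ with the following property.
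Every closed Riemannian $n$-manifold $(M,g)$ with $\sec\ge-1$ has a smooth metric $g'\le g$, invariant under the isometries of $g$, such that
\begin{enumerate}
\item $\Sc_{g'}\ge-2n(n-1)$ everywhere;
\item $\Sc_{g'}>0$ at every point $p$ such that $B(p,1)$ does not meet $M_{\eta,r}$.
\end{enumerate}
In particular, if $M_{\eta,r}$ is empty, then $M$ admits a metric of positive scalar curvature.
\end{thm}

In the language of Guth \cite{Gu}, the last statement says that a positive lower bound for the macroscopic scalar curvature at scale $1$ produces genuine positive scalar curvature, provided the sectional curvature is not too negative.
We obtain the following answers to Problem \ref{prob:main}.

\begin{cor}\label{cor:point}
There exists $\varepsilon(n)>0$ such that a closed Riemannian $n$-manifold with $\sec\cdot\diam^2\ge-\varepsilon(n)$ either admits a metric of positive scalar curvature or is diffeomorphic to an infranilmanifold.
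\end{cor}

\begin{cor}\label{cor:fiber}
Let $M$ and $X$ be as in Problem \ref{prob:main}, with Gromov-Hausdorff distance small enough in terms of $n$ and $X$.
Then either $M$ admits a metric of positive scalar curvature, or the regular fiber $F_X$ over the top stratum is homotopy equivalent to an infranilmanifold of dimension $n-k$.
\end{cor}

\begin{rem}
The two alternatives in Corollary \ref{cor:point} exclude each other \cite{GL}.
The corollary proves Conjecture \ref{conj:CW} without the conformal requirement.
Read as a statement about each individual metric, that requirement is false; see Remark \ref{rem:conf}.
\end{rem}

\begin{rem}
Outside the class of infranilmanifolds, every obstruction to positive scalar curvature now obstructs almost nonnegative curvature.
Besides the $\hat A$-genus, this includes Hitchin's invariant \cite{H} and obstructions that need no spin structure, such as the Seiberg-Witten invariants when $b^+>1$.
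\end{rem}

\begin{rem}
Applied to the collapse along the orbits of a nonabelian group, Corollary \ref{cor:fiber} recovers the theorem of Lawson and Yau, since the principal orbits are not aspherical.
The corollary also shows that the term of the top stratum in \eqref{eq:euler} vanishes unless $M$ admits positive scalar curvature.
We do not determine the fibers over the lower strata.
\end{rem}

\begin{rem}
A lower Ricci bound is not enough for any of the three results, as a Ricci-flat K3 surface of small diameter shows.
\end{rem}

The proof has two parts.
First we show that a large \textit{average} of scalar curvature can be turned into pointwise positivity.
Conformal changes cannot do this, because the curvature may concentrate on a set of arbitrarily small capacity.
We instead realize the new metric on a spacelike hypersurface in the Lorentzian cone over $M$, which we obtain from an existence theorem of Gerhardt \cite{Ge}.
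Its equation is chosen so that the Ricci term in a Minkowski-type integral formula cancels exactly.
Second, we show that where the average is bounded, the generic fiber is aspherical.
This step is of the same nature as the almost flat manifold theorem announced in \cite{CW}, of which we have not seen a written proof.
We claim no priority for statements of that kind, nor for the vanishing of the $\hat A$-genus.

\step{Organization}
Section \ref{sec:pre} sets up notation and states the results we use.
Section \ref{sec:prf} contains the construction of the metric and the proofs of Theorem \ref{thm:main} and its corollaries.
The asphericity of fibers is proved in Appendix \ref{sec:A}.

\section{Preliminaries}\label{sec:pre}

We write $\avg_Bu$ for the average of $u$ over $B$, $C$ for positive constants depending only on $n$, and $o(1)$ for quantities that tend to $0$ as $j\to\infty$.
We pass to subsequences without comment.
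A statement that holds for a parameter tending to its limit \textit{slowly} is obtained by the usual diagonal argument.
Note that $\sec\ge-1$ implies
\begin{equation}\label{eq:rm}
|\Rm|\le C(\Sc+n^2).
\end{equation}

\begin{dfn}\label{dfn:flat}
A sequence $(M_j,p_j)$ of pointed Riemannian $n$-manifolds, possibly incomplete, is \textit{flat in mean} if $\sec\ge-o(1)$ and, for every $R>0$, the closed ball $\bar B(p_j,R)$ is compact for large $j$ and
\[\avg_{B(p_j,R)}|\Rm|\to0.\]
\end{dfn}

The limit of such a sequence is an Alexandrov space of nonnegative curvature.
A \textit{splitting map} is a sequence of smooth maps $y_j:B(p_j,R_j)\to\R^k$, where $R_j\to\infty$, such that $y_j(p_j)=0$ and $\langle\nabla y_j^a,\nabla y_j^b\rangle\to\delta_{ab}$ uniformly.
Horizontal lifts of lines converge to lines.
Hence the limit space splits as $\R^k\times K$, and $y_j$ converges to the projection.
Conversely, if the limit is $\R^k\times K$, then smoothed distance functions from far points give a splitting map.
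We also need the local form of Yamaguchi's fibration theorem \cite{Y}: if the limit is $\R^k\times T^d$, where $T^d$ is a flat torus, then there are smooth maps $B(p_j,R_j)\to\R^k\times T^d$ that converge to the identity and are $o(1)$-almost Riemannian submersions.

Suppose that $K$ is compact.
For fixed $\rho>0$ and large $j$, let $U_j(\rho)$ be the part of $\{|y_j|<\rho\}$ that lies in $B(p_j,\rho+\diam K+1)$.
Then $y_j$ is a proper submersion on $U_j(\rho)$, so that
\begin{equation}\label{eq:prod}
U_j(\rho)\cong F_j\times B^k(\rho),
\end{equation}
where $B^k(\rho)$ is the Euclidean ball and $F_j$ is a closed manifold of dimension $n-k$.
We call $F_j$ the \textit{fiber} of $y_j$.
Every ball $B(p_j,R)$ is contained in some $U_j(\rho)$.
In particular $F_j$ is a retract of a ball, and hence is connected.

\begin{prop}\label{prop:asph}
Let $(M_j,p_j)$ be flat in mean and converge to $\R^k\times K$, where $K$ is compact.
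Then the fiber of any splitting map to $\R^k$ is aspherical for large $j$.
\end{prop}

The proof is given in Appendix \ref{sec:A}.
We combine it with two known theorems.
Let $\Gamma_\delta(p)$ be the image of $\pi_1(B(p,\delta))$ in $\pi_1(B(p,2))$.

\begin{thm}[{Kapovitch-Wilking \cite{KW}, Naber-Zhang \cite[Proposition 5.4]{NZ}}]\label{thm:NZ}
For any $n$ and $\varepsilon>0$ there exists $\delta\in(0,1/2)$ such that the following holds for every closed $n$-manifold with $\Ric\ge-(n-1)$.
The group $\Gamma_\delta(p)$ is virtually nilpotent.
If its rank is $n-k$ and $B(p,2)$ is $\delta$-close to $B^k(2)$, then for some $\rho\in(\delta,1)$ the $\rho$-ball around a lift of $p$ in the universal cover of $B(p,2)$ is $\varepsilon\rho$-close to $B^n(\rho)$.
\end{thm}

\begin{thm}[{Huang-Kong-Rong-Xu \cite[Theorem A]{HKRX}}]\label{thm:HKRX}
For any $n$ and $v>0$ there exists $\varepsilon>0$ such that a closed $n$-manifold with $\Ric\ge-(n-1)$ and $\diam<\varepsilon$, whose universal cover contains a unit ball of volume at least $v$, is diffeomorphic to an infranilmanifold.
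\end{thm}

Next we recall regular fibers.
Let $x\in X$, and let $r>0$ be so small that the distance from $x$ has no critical points in $\bar B(x,r)\setminus\{x\}$.
If $M$ is close enough to $X$ and $\hat x\in M$ corresponds to $x$, then $\bar B(\hat x,r)$ is a \textit{regular fiber} over $x$.
Its homotopy type depends only on the stratum containing $x$ \cite[Lemma 5.11]{F:good}.
The top stratum is the complement of all proper extremal subsets.
It contains every point whose tangent cone is Euclidean.

Finally, let $\Sigma$ be a spacelike hypersurface in a time-oriented Lorentzian manifold.
Let $\nu$ be its past-directed unit normal and $A=\bar\nabla\nu$ its shape operator.
We denote by $\sigma_1$ and $\sigma_2$ the first two elementary symmetric functions of the eigenvalues of $A$.
The hypersurface is \textit{admissible} at a point if $\sigma_1>0$ and $\sigma_2>0$ there.
In that case $\sigma_1^2>|A|^2$, so $T=\sigma_1I-A$ is positive definite.

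\begin{thm}[{Gerhardt \cite[Theorem 0.2]{Ge}}]\label{thm:Ge}
Let $N$ be a globally hyperbolic Lorentzian manifold with a compact Cauchy hypersurface.
Let $\Omega\subset N$ be the region between two smooth, closed, connected, achronal spacelike hypersurfaces $\Sigma_1$ and $\Sigma_2$, where $\Sigma_1$ lies in the past of $\Sigma_2$.
Assume that $\bar\Omega$ carries a function with positive definite Hessian.
Let $\psi(z,\nu)$ be a smooth function of $z\in\bar\Omega$ and a past-directed timelike vector $\nu$ at $z$.
Assume that $\psi\ge c_1>0$ on unit vectors, and that
\[|\nabla_z\psi|\le c_2(1+|\nu|^2),\qquad|\nabla_\nu\psi|\le c_3(1+|\nu|)\]
with respect to an auxiliary Riemannian metric.
If $\Sigma_2$ is admissible with $\sigma_2\ge\psi$, and if $\sigma_2\le\psi$ at the admissible points of $\Sigma_1$, then $\bar\Omega$ contains an admissible spacelike graph over the Cauchy hypersurface that satisfies $\sigma_2=\psi$.
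\end{thm}

The solution is smooth by elliptic regularity.

\section{Proof}\label{sec:prf}

We begin with the construction of the metric, which uses only a Ricci bound.

\begin{prop}\label{prop:def}
There exists $\Lambda=\Lambda(n)$ such that every closed $n$-manifold $(M,g)$ with $\Ric\ge-(n-1)g$ has a smooth metric $g'\le g$, invariant under the isometries of $g$, with the following properties:
$\Sc_{g'}\ge-2n(n-1)$ everywhere, and $\Sc_{g'}(p)>0$ whenever $\avg_{B(p,1)}\Sc_g>\Lambda$.
\end{prop}

\begin{proof}
Put $m=n(n-1)$.
Replacing $g$ by $2g$, we may assume that $\Ric\ge-\frac12(n-1)g$.
We then have to prove the statement with the lower bound $-m$ and with balls of radius $\sqrt2$.
Set
\[s=\Sc_g+m\ge m/2,\qquad q=s/2+m.\]

\step{The equation}
Consider $N=(0,\infty)\times M$ with the Lorentzian metric $-dt^2+t^2g$, time-oriented so that $t$ decreases toward the future.
Its Ricci tensor $\Ric_N$ annihilates $\partial_t$ and equals $\Ric_g+(n-1)g$ on $TM$.
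Thus $\Ric_N$ is positive semidefinite, and $\Sc_N=s/t^2$.
We look for an admissible graph $\Sigma$ over $M$ satisfying
\begin{equation}\label{eq:pde}
2\sigma_2=\Ric_N(\nu,\nu)+\frac qt.
\end{equation}
The right hand side is positive and is a quadratic polynomial in $\nu$, so it satisfies the growth conditions of Theorem \ref{thm:Ge}.
The function $1/t$ has the positive definite Hessian $2t^{-3}dt^2+t^{-1}g$.
A level set of $t$ has $\nu=\partial_t$ and $A=I/t$.
Hence it is admissible, and the two sides of \eqref{eq:pde} are $m/t^2$ and $q/t$ on it.
We may therefore take $\Sigma_1=\{t=1\}$ and $\Sigma_2=\{t=m/\max q\}$.
This gives a solution $\Sigma$ on which $t\le1$.

We write $\Sigma$ as the graph $t=e^f$, where $f$ is a function on $M$.
The induced metric is
\[g'=t^2(g-df^2)\le g.\]
Since $\Sigma$ is spacelike, $|df|_g<1$.

The solution is unique, so $g'$ is invariant under the isometries of $g$.
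Indeed, let $t_1$ and $t_2$ be two solutions and put $\lambda=\max(t_2/t_1)$.
Multiplication of $t$ by $\lambda$ is a homothety of $N$, so the graph of $\lambda t_1$ satisfies \eqref{eq:pde} with $q/\lambda$ in place of $q$.
At a point where it touches the graph of $t_2$, its shape operator is at least that of the latter.
Monotonicity of $\sigma_2$ on admissible operators gives $q/\lambda\ge q$.
Thus $t_2\le t_1$, and the reverse inequality follows by symmetry.

\step{The scalar curvature}
By the Gauss equation, \eqref{eq:pde}, and $t\le1$,
\begin{align*}
\Sc_{g'}&=\Sc_N+2\Ric_N(\nu,\nu)-2\sigma_2\\
&=\frac{s-tq}{t^2}+\Ric_N(\nu,\nu)\ge\frac{s/2-tm}{t^2}\ge m\,\frac{1/4-t}{t^2}.
\end{align*}
The last expression is always at least $-m$, and it is positive if $t<1/4$.
Hence it remains to prove that
\begin{equation}\label{eq:goal}
t(p)\ge1/4\quad\Longrightarrow\quad\avg_{B(p,\sqrt2)}q\le C.
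\end{equation}

\step{Two identities}
Until the end of the proof, gradients, divergences, and inner products refer to $g'$ unless indicated otherwise.
The field $Z=t\partial_t$ satisfies $\bar\nabla Z=I$.
Along $\Sigma$ we have $Z=Z^\top+V\nu$, where
\[Z^\top=-t^2\nabla f,\qquad V=\frac t{\sqrt{1-|df|_g^2}}\ge t.\]
The volume elements are related by
\begin{equation}\label{eq:vol}
V\,d\vol_{g'}=t^{n+1}d\vol_g,\qquad d\vol_{g'}\le t^nd\vol_g.
\end{equation}
Differentiating the decomposition of $Z$ gives $\nabla Z^\top=I-VA$.
Hence
\begin{equation}\label{eq:div1}
\dv Z^\top=n-V\sigma_1.
\end{equation}
The Codazzi equation gives $\dv T=-\Ric_N(\nu,\cdot)$.
Since $\Ric_N(\nu,Z)=0$, it follows that $(\dv T)(Z^\top)=V\Ric_N(\nu,\nu)$.
Moreover $\tr T=(n-1)\sigma_1$ and $\tr(TA)=2\sigma_2$.
Therefore, by \eqref{eq:pde},
\begin{equation}\label{eq:div2}
\dv(TZ^\top)=(n-1)\sigma_1-V\bigl(2\sigma_2-\Ric_N(\nu,\nu)\bigr)=(n-1)\sigma_1-\frac{Vq}t.
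\end{equation}

\step{Localization}
Let $\zeta=\exp(-n\,d_g(p,\cdot))$ and $w_a=t^a\zeta^2$.
We claim that, for $a\ge4n+1$ and any positive semidefinite symmetric endomorphism $Q$ of $T\Sigma$,
\begin{equation}\label{eq:weight}
\langle QZ^\top,\nabla w_a\rangle\le4n^2w_a\tr Q
\end{equation}
almost everywhere.
To see this, we write
\[d\log\zeta=\beta\,df+\alpha,\qquad|\beta|\le2n,\quad|\alpha|_{g'}\le2n/t.\]
Where $|df|_g<1/2$, take $\beta=0$ and use $g'\ge\frac34t^2g$.
Elsewhere, take $\alpha$ to be $g$-orthogonal to $df$; then $|\alpha|_{g'}=|\alpha|_g/t$.
Now $dw_a=w_a((a+2\beta)df+2\alpha)$ and $a+2\beta\ge1$.
Regarding $Q$ as a bilinear form, we get
\[\langle Q\nabla f,\nabla w_a\rangle\ge w_a\bigl(Q(df,df)+2Q(df,\alpha)\bigr)\ge-w_aQ(\alpha,\alpha)\ge-4n^2t^{-2}w_a\tr Q.\]
Multiplying by $-t^2$ proves \eqref{eq:weight}.

Multiply \eqref{eq:div2} by $w_{4n+2}$, integrate by parts, and use \eqref{eq:weight} with $Q=T$.
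Do the same with \eqref{eq:div1}, $w_{4n+1}$, and $Q=I$.
We obtain
\[\int_\Sigma w_{4n+1}Vq\le C\int_\Sigma w_{4n+2}\,\sigma_1,\qquad\int_\Sigma w_{4n+1}V\sigma_1\le C\int_\Sigma w_{4n+1}.\]
Since $\sigma_1>0$ and $V\ge t$, the right hand integral in the first inequality is at most the left hand integral in the second.
By \eqref{eq:vol} and $t\le1$, we conclude that
\[\int_M\zeta^2t^{5n+2}q\,d\vol_g\le C\int_M\zeta^2t^{5n+1}\,d\vol_g\le C\int_M\zeta^2\,d\vol_g\le C\vol_gB(p,\sqrt2),\]
where the last step uses the Bishop-Gromov inequality.
If $t(p)\ge1/4$, then $t\ge e^{-2}/4$ on $B(p,\sqrt2)$, because $f=\log t$ is $1$-Lipschitz.
This proves \eqref{eq:goal}.
\end{proof}

Next we examine the balls on which the average is bounded.

\begin{prop}\label{prop:gen}
Let $M_j$ be closed $n$-manifolds with $\sec\ge-1$ such that $\avg_{B(p_j,1)}\Sc\le\Lambda$.
Suppose $(M_j,p_j)$ converges to a $k$-dimensional space $(X,p)$.
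Then there are a point $x\in B(p,1)$ with tangent cone $\R^k$ and points $x_j\in M_j$ converging to $x$ such that the following hold.
\begin{enumerate}
\item For any $r_j\to0$, we have $\liminf_{j\to\infty}\tilde V(x_j,r_j)/(\omega_nr_j^n)\ge1$.
\item For large $j$, the regular fiber over $x$ is homotopy equivalent to an infranilmanifold of dimension $n-k$.
\end{enumerate}
\end{prop}

\begin{proof}
Normalize the volume so that $B(p_j,1)$ has measure $1$.
On these balls, the measures $\vol$ and $|\Rm|\vol$ converge to finite measures $\mu_0$ and $\mu_1$, by \eqref{eq:rm}.
The measure $\mu_0$ is locally doubling, and $\mu_0$-almost every point has a Euclidean tangent cone \cite{CC}.
By differentiation of measures, we can choose such a point $x\in B(p,1)$ with
\[\limsup_{\rho\to0}\frac{\mu_1(\bar B(x,\rho))}{\mu_0(B(x,\rho))}<\infty.\]
Take $x_j\to x$, and let $\rho_j\to0$ slowly.
Then $(\rho_j^{-1}M_j,x_j)$ is flat in mean and converges to $\R^k$.
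Let $F_j$ be the fiber of a splitting map for this sequence.
It is aspherical by Proposition \ref{prop:asph}.

We now work in the rescaled metrics, in which $\diam F_j\to0$.
For fixed $\delta\in(0,1/2)$ and large $j$,
\[F_j\subset B(x_j,\delta)\subset U_j(2\delta)\subset B(x_j,2)\subset U_j(3).\]
By \eqref{eq:prod}, this shows that $\Gamma_\delta(x_j)\cong\pi_1(F_j)$.
This group is virtually nilpotent by Theorem \ref{thm:NZ}.
As the fundamental group of a closed aspherical manifold, it is torsion-free and its rank equals $\dim F_j=n-k$.
Hence it is the fundamental group of an infranilmanifold of dimension $n-k$ \cite{D}, and $F_j$ is homotopy equivalent to that manifold.

Let us prove (1).
We may assume that $r_j/\rho_j\to0$.
Fix $\eta>0$.
By Theorem \ref{thm:NZ} and volume convergence \cite{Co}, the universal cover of $B(x_j,2)$ contains a ball around a lift of $x_j$ whose radius is bounded below and whose volume is at least $1-\eta$ times the Euclidean one.
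By the Bishop-Gromov inequality, the concentric ball of radius $r_j/\rho_j$ has volume ratio at least $1-\eta-o(1)$.
Passing to the universal cover of the smaller ball $B(x_j,r_j/\rho_j)$ does not decrease this volume.
Since $\eta$ is arbitrary, (1) follows.

Let us prove (2).
Since $\rho_j\to0$ slowly, the distance from $x_j$ has no critical points between the rescaled radius $1$ and the radius that defines the regular fiber.
So the regular fiber is homotopy equivalent to $\bar B(x_j,1)$, and in the chain
\[F_j\subset\bar B(x_j,1)\subset U_j(2)\subset\bar B(x_j,3)\]
the composition of any two consecutive inclusions is a homotopy equivalence.
Therefore all three inclusions are homotopy equivalences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g'$ be the metric of Proposition \ref{prop:def}.
It suffices to find $r$ such that $B(p,1)$ meets $M_{\eta,r}$ whenever $\avg_{B(p,1)}\Sc\le\Lambda$.
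If there were no such $r$, we would have counterexamples $(M_j,p_j)$ with $r_j\to0$.
This contradicts Proposition \ref{prop:gen}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
Rescale so that $\sec\ge-1$ and $\diam M\le\sqrt\varepsilon$, where $\sqrt\varepsilon<r=r(n,1/2)$ and $r\le1$.
Suppose $M$ does not admit positive scalar curvature.
By Theorem \ref{thm:main}, there is a point $x$ with $\tilde V(x,r)\ge\omega_nr^n/2$.
Since $B(x,r)=M$, Theorem \ref{thm:HKRX} applies with $v=\omega_nr^n/2$, provided $\varepsilon$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fiber}]
Suppose that $M_j$ converges to $X$ and that no $M_j$ admits positive scalar curvature.
By Proposition \ref{prop:def}, there are points $p_j$ with $\avg_{B(p_j,1)}\Sc\le\Lambda$.
The point $x$ given by Proposition \ref{prop:gen} lies in the top stratum.
Hence $F_X$ has the required homotopy type along a subsequence, and the claim follows by contradiction.
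\end{proof}

\begin{rem}
For $n\ge3$, the Yamabe constant of $g'$ is at least minus the $L^{n/2}$ norm of the negative part of $\Sc_{g'}$.
Thus Theorem \ref{thm:main} bounds the Yamabe invariant of $M$ from below by $-2n(n-1)\vol_g(U)^{2/n}$, where $U$ is the $1$-neighborhood of $M_{\eta,r}$.
\end{rem}

\begin{rem}\label{rem:conf}
The metric in Corollary \ref{cor:point} cannot always be chosen conformal to the given one.
Let $H$ be a Heisenberg nilmanifold of dimension $3$, with a locally homogeneous metric satisfying $|{\sec}|\le\varepsilon$ and $\diam\le1/2$.
Its scalar curvature is a negative constant.
Let $S$ be the surface of a small regular tetrahedron, with each vertex rounded off inside a disc of radius $\rho$ so that the curvature remains nonnegative.
Then $S\times H$ has $\sec\ge-\varepsilon$ and $\diam\le1$, and it is not covered by a nilmanifold.
Let $u$ be a logarithmic cutoff function on $S$ that vanishes on the four discs and equals $1$ outside the concentric discs of radius $\sqrt\rho$.
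As $\rho\to0$, the Dirichlet energy of $u$ tends to $0$, whereas $\int_{S\times H}\Sc\cdot u^2$ tends to a negative number.
So the conformal Laplacian has a negative eigenvalue for small $\rho$, and no conformal metric has positive scalar curvature.
\end{rem}

\appendix

\section{}\label{sec:A}

Here we prove Proposition \ref{prop:asph}.
We count geodesics by integrating the Jacobian of the exponential map, as Berger and Bott did \cite{BB}.
We use the count to build a substitute for the universal cover out of short paths, in the manner of Gromov \cite{G}.
The lower curvature bound enters through the fact that the Jacobian at a geodesic of index $1$ is bounded \textit{linearly} by the curvature along it.

Throughout, $(M_j,p_j)$ is flat in mean and $\sec\ge-\varepsilon_j$, where $\varepsilon_j\to0$.
Let $\Omega^\ell(x,y)$ be the space of piecewise smooth paths from $x$ to $y$ of length less than $\ell$.
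For $s\le\ell$, let $b(x,y;s,\ell)$ be the number of its components that contain a path of length less than $s$, and put
\[b(x;s,\ell)=\int b(x,y;s,\ell)\,dy.\]

\begin{lem}\label{lem:count}
For any $L>0$ there are points $x_j$ with $d(x_j,p_j)\to0$ such that
\[b(x_j;s,\ell)\to\omega_ns^n\qquad\text{for all }0<s\le\ell\le L.\]
\end{lem}

\begin{proof}
For $v\in T_xM_j$ with $|v|<L$, let $c_v(t)=\exp_x(tv)$, $0\le t\le1$.
Let $R_v(t)$ be the Jacobi operator $R(\cdot,c_v')c_v'$ written in a parallel frame, and put
\[\tau(v)=\int_0^1\tr|R_v(t)|\,dt.\]
By Liouville's theorem,
\[\int_{B(p_j,1)}\int_{|v|<L}\tau(v)\,dv\,dx\le CL^{n+2}\int_{B(p_j,1+L)}|\Rm|=o(1)\vol B(p_j,1).\]
By the Bishop-Gromov inequality, we can therefore choose $x=x_j$ with $d(x_j,p_j)\to0$ such that
\begin{equation}\label{eq:tau}
\int_{|v|<L}\tau(v)\,dv\to0.
\end{equation}

Let $\mathcal G$ be the inverse of $-d^2/dt^2$ on $L^2([0,1],\R^n)$ with Dirichlet boundary conditions.
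Let $\lambda_i$ be the eigenvalues of the trace class operator $\mathcal G^{1/2}R_v\mathcal G^{1/2}$.
The index of $c_v$ is the number of $\lambda_i$ greater than $1$, and the Jacobian of $\exp_x$ at $v$ is
\[J(v)=\prod_i(1-\lambda_i).\]
This is the classical Gelfand-Yaglom formula: if $R_v$ is replaced by $zR_v$, both sides become entire functions of $z$ of order less than $1$, with the same zeros and the same value at $0$.
The kernel of $\mathcal G$ equals $t(1-t)I$ on the diagonal, and $R_v\ge-\varepsilon_jL^2$.
Hence the positive $\lambda_i$ sum to at most $\tau(v)$, and the negative ones sum to at least $-n\varepsilon_jL^2$.
It follows that:
\begin{itemize}
\item if $\tau(v)<1$, then the index is $0$ and $J(v)\ge1-\tau(v)$;
\item if the index is $0$, then $|J(v)|\le\exp(n\varepsilon_jL^2)$;
\item if the index is $1$, then $|J(v)|\le\tau(v)\exp(n\varepsilon_jL^2)$.
\end{itemize}
Let $N_i(y;s)$ be the number of geodesics from $x$ to $y$ of index $i$ and length less than $s$.
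The area formula and \eqref{eq:tau} give
\begin{equation}\label{eq:N}
\int N_0(y;s)\,dy\to\omega_ns^n,\qquad\int N_1(y;\ell)\,dy\to0.
\end{equation}

For almost every $y$, the space $\Omega^\ell(x,y)$ is homotopy equivalent to a finite complex with one $i$-cell for each geodesic of index $i$ and length less than $\ell$ \cite[\S16--17]{Mi}.
Each component contains a shortest path, which has index $0$.
Each $1$-cell merges at most two components.
Therefore
\[N_0(y;s)-N_1(y;\ell)\le b(x,y;s,\ell)\le N_0(y;s),\]
and the lemma follows from \eqref{eq:N}.
\end{proof}

\begin{lem}\label{lem:cover}
There are points $x_j$ with $d(x_j,p_j)\to0$, and local isometries $\pi_j:(\hat M_j,\hat x_j)\to(M_j,x_j)$, with the following properties for every $R>0$ and all large $j$.
\begin{enumerate}
\item The closed ball $\bar B(\hat x_j,R)$ is compact, and $(\hat M_j,\hat x_j)$ converges to $(\R^n,0)$.
\item If $z,z'\in B(\hat x_j,R)$ have the same image, then there is a unique isometric embedding $\gamma:B(\hat x_j,5R)\to\hat M_j$ such that $\pi_j\circ\gamma=\pi_j$ and $\gamma(z)=z'$.
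\end{enumerate}
\end{lem}

\begin{proof}
By rescaling and a diagonal argument, it suffices to carry out the construction at one fixed scale.
Put $a=100n$, and take $x=x_j$ from Lemma \ref{lem:count} with $L=11a$.
We call a loop at $x$ \textit{$\ell$-trivial} if it is null-homotopic through loops at $x$ of length less than $\ell$.

We claim that, for large $j$, every $10a$-trivial loop $\gamma$ of length less than $20$ is $4a$-trivial.
Suppose not, and let $c$ be any path of length less than $a$ from $x$ to a point $y$.
Then $c$ and $\gamma c$ lie in the same component of $\Omega^{11a}(x,y)$.
They lie in different components of $\Omega^{2a}(x,y)$, for otherwise the homotopy $\gamma\simeq\gamma cc^{-1}\simeq cc^{-1}\simeq1$ would show that $\gamma$ is $4a$-trivial.
Hence
\[2\,b(x;a,11a)\le b(x;a+20,2a).\]
Since $(1+20/a)^n<2$, this contradicts Lemma \ref{lem:count}.

For paths $c$ and $c'$ of length less than $10$ from $x$ to a common endpoint, write $c\sim c'$ if $cc'^{-1}$ is $4a$-trivial.
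Concatenating such loops, or conjugating them by short loops, increases the lengths in a null-homotopy by less than $a$.
So the claim implies that $\sim$ is an equivalence relation.
It also implies that, for a path $e$ and a loop $\gamma$,
\begin{equation}\label{eq:equiv}
c\sim c'\iff ce\sim c'e,\qquad c\sim c'\iff\gamma c\sim\gamma c',
\end{equation}
as long as all the paths involved have length less than $10$.

Let $\hat M_j$ be the set of equivalence classes, $\hat x_j$ the class of the constant path, and $\pi_j$ the endpoint map.
As in the construction of the universal cover, we obtain charts by appending short geodesics to a path.
By \eqref{eq:equiv}, these charts make $\hat M_j$ a Hausdorff manifold and $\pi_j$ a local diffeomorphism.
We give $\hat M_j$ the pullback metric.
The distance from $\hat x_j$ to a class is the infimum of the lengths of its members.
The ball $\bar B(\hat x_j,9)$ is compact, being the image of a closed ball under the exponential map.

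Equivalent paths lie in the same component of $\Omega^{11a}(x,y)$.
Hence
\[\vol B(\hat x_j,9)\ge b(x;9,11a)\to\omega_n9^n.\]
By the rigidity of almost maximal volume \cite{Co}, \cite{CC}, the smaller concentric balls converge to Euclidean balls.
This proves (1).

If $z=[c]$ and $z'=[c']$ lie in $B(\hat x_j,1)$ and have the same image, choose $c$ and $c'$ of length less than $1$.
By \eqref{eq:equiv}, the map $[e]\mapsto[c'c^{-1}e]$ is well defined and injective on $B(\hat x_j,8)$.
It commutes with $\pi_j$ and sends $z$ to $z'$.
Such a map is determined by its value at one point, since its domain is connected.
This proves (2).
\end{proof}

We call the maps $\gamma$ in Lemma \ref{lem:cover} \textit{deck maps}.
As in equivariant Gromov-Hausdorff convergence \cite{FY}, their limits form a closed subgroup $G$ of $\Isom(\R^n)$, and $M_j$ converges to $\R^n/G$.

\begin{lem}\label{lem:torus}
Suppose that $M_j$ converges to $\R^k\times K$, where $K$ is compact and of dimension $d\ge1$.
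Then there are $R_j\to\infty$ and finite coverings $M_j'$ of $B(x_j,R_j)$, of bounded degree, that converge to $\R^k\times T^d$ for a flat torus $T^d$.
\end{lem}

\begin{proof}
The composition $\R^n\to\R^n/G\to\R^k$ is a submetry, and hence an orthogonal projection.
Thus $G$ acts trivially on $\R^k$ and cocompactly on $\R^{n-k}$.
The identity component $G_0$, like every connected Lie group of Euclidean isometries, has an orbit $W$ that is an affine subspace \cite{DS}.
It preserves the decomposition $\R^{n-k}=W\times W^\perp$.
The union of its affine orbits is $W\times P$, where $P$ is the fixed subspace of $G_0$ in $W^\perp$.
This union is invariant under $G$, so $P=W^\perp$ by cocompactness.
Therefore the orbits of $G_0$ are the translates of $W$, and $G$ acts on $W^\perp=\R^d$ through a crystallographic group.
By Bieberbach's theorem, the elements that act on $W^\perp$ by translations form an open normal subgroup $G'$ of finite index.
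We have $\R^n/G'=\R^k\times T^d$.

Fix $R$.
For large $j$, each deck map $\gamma$ that moves $\hat x_j$ by at most $4R$ is close to elements of exactly one coset $[\gamma]\in G/G'$.
This assignment respects composition.
Let $M_j'$ be the quotient of $B(\hat x_j,R)\times G/G'$ by the relation
\[(z,h)\sim(\gamma(z),[\gamma]h),\qquad z,\gamma(z)\in B(\hat x_j,R).\]
By Lemma \ref{lem:cover}(2), this is a covering of $B(x_j,R)$ of degree $|G/G'|$.
If $R=R_j\to\infty$ slowly, then $M_j'$ converges to $(\R^n\times G/G')/G=\R^n/G'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:asph}]
We use downward induction on $k$.
If $k=n$, the fiber is a point.
Let $k<n$, and let $y_j$ be a splitting map with fiber $F_j$.

First we reduce to the case where $K$ is not a point.
Suppose it is a point.
By the maximal inequality, there are points $z_j\in B(p_j,1)$ such that
\[\avg_{B(z_j,\rho)}|\Rm|\le1\qquad\text{for all }\rho\le1.\]
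By \eqref{eq:prod}, the fiber of $y_j$ through $z_j$ is diffeomorphic to $F_j$.
Its diameter $\rho_j$ is positive and tends to $0$.
Then $(\rho_j^{-1}M_j,z_j)$ is flat in mean, and $\rho_j^{-1}(y_j-y_j(z_j))$ is a splitting map for it.
Horizontal lifts show that the fibers through $z_j$ converge to the fiber of the limit map.
So the new limit is $\R^k\times K'$ with $\diam K'=1$.

Now let $d=\dim K\ge1$, and take the coverings $M_j'$ of Lemma \ref{lem:torus}.
They are flat in mean because their degrees are bounded.
Yamaguchi's theorem gives open sets $U_j'\subset M_j'$ that are fiber bundles over $B^k(1)\times T^d$.
Rescale slowly at a point of one of the fibers.
The resulting sequence is flat in mean and converges to $\R^{k+d}$, and the rescaled bundle projection is a splitting map for it.
By the induction hypothesis, its fiber is aspherical.
Hence $U_j'$ is aspherical.

Let $F_j'\subset M_j'$ be the preimage of $F_j$.
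It is the fiber of the lifted splitting map, which converges to the projection $\R^k\times T^d\to\R^k$.
By \eqref{eq:prod}, for large $j$ we have
\[F_j'\subset U_j'\subset F_j'\times B^k(2).\]
Thus $F_j'$ is a retract of $U_j'$, and so it is aspherical.
Since $F_j'$ covers $F_j$, the same is true of $F_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S. Alesker, \textit{Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces}, Arnold Math. J. \textbf{4} (2018), 1--17.

\bibitem{BB} M. Berger and R. Bott, \textit{Sur les vari\'et\'es \`a courbure strictement positive}, Topology \textbf{1} (1962), 301--311.

\bibitem{CW} E. Cabezas-Rivas, \textit{A generalization of Gromov's almost flat manifold theorem} (Imperial College London) and \textit{Almost non-negative curvature, what's new?} (T\"ubingen, 2016), abstracts of lectures on joint work with B. Wilking.

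\bibitem{CC} J. Cheeger and T. H. Colding, \textit{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{CFG} J. Cheeger, K. Fukaya, and M. Gromov, \textit{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992), 327--372.

\bibitem{CGH} X. Chen, J. Ge, and F. Han, \textit{Almost nonnegative Ricci curvature and new vanishing theorems for genera}, arXiv:2209.11951.

\bibitem{Co} T. H. Colding, \textit{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997), 477--501.

\bibitem{D} K. Dekimpe, \textit{Almost-Bieberbach groups: affine and polynomial structures}, Lecture Notes in Math. 1639, Springer, 1996.

\bibitem{DS} A. J. Di Scala, \textit{Minimal homogeneous submanifolds in Euclidean spaces}, Ann. Global Anal. Geom. \textbf{21} (2002), 15--18.

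\bibitem{F:good} T. Fujioka, \textit{Application of good coverings to collapsing Alexandrov spaces}, Pacific J. Math. \textbf{316} (2022), 335--365.

\bibitem{F:euler} T. Fujioka, \textit{Euler characteristics of collapsing Alexandrov spaces}, arXiv preprint, 2022.

\bibitem{FY} K. Fukaya and T. Yamaguchi, \textit{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. \textbf{136} (1992), 253--333.

\bibitem{Ge} C. Gerhardt, \textit{Hypersurfaces of prescribed scalar curvature in Lorentzian manifolds}, J. Reine Angew. Math. \textbf{554} (2003), 157--199.

\bibitem{G} M. Gromov, \textit{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978), 231--241.

\bibitem{GL} M. Gromov and H. B. Lawson, \textit{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem{Gu} L. Guth, \textit{Metaphors in systolic geometry}, Proceedings of the ICM 2010, Vol. II, 745--768.

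\bibitem{H} N. Hitchin, \textit{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{HKRX} H. Huang, L. Kong, X. Rong, and S. Xu, \textit{Collapsed manifolds with Ricci bounded covering geometry}, Trans. Amer. Math. Soc. \textbf{373} (2020), 8039--8057.

\bibitem{KW} V. Kapovitch and B. Wilking, \textit{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{LY} H. B. Lawson and S.-T. Yau, \textit{Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres}, Comment. Math. Helv. \textbf{49} (1974), 232--244.

\bibitem{L} J. Lott, \textit{$\hat A$-genus and collapsing}, J. Geom. Anal. \textbf{10} (2000), 529--543.

\bibitem{Mi} J. Milnor, \textit{Morse theory}, Ann. of Math. Stud. 51, Princeton University Press, 1963.

\bibitem{NZ} A. Naber and R. Zhang, \textit{Topology and $\epsilon$-regularity theorems on collapsed manifolds with Ricci curvature bounds}, Geom. Topol. \textbf{20} (2016), 2575--2664.

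\bibitem{PP} G. Perelman and A. Petrunin, \textit{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, St. Petersburg Math. J. \textbf{5} (1994), 215--227.

\bibitem{Y} T. Yamaguchi, \textit{Collapsing and pinching under a lower curvature bound}, Ann. of Math. \textbf{133} (1991), 317--357.

\end{thebibliography}

\end{document}
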